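\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fil}{\mathrm{Fil}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\dst}{\mathbf{D}_{\mathrm{st}}}
\newcommand{\ddR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\bdR}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\on}{\operatorname}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thA}{Theorem A}
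\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}

\title{Filtered $(\phi,N)$-modules and representations coming from geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80, 11S20, 14F30, 14G22}
\keywords{$p$-adic representations, filtered $(\phi,N)$-modules, de Rham local systems, Griffiths transversality, locally analytic vectors}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $W(\overline{\FF}_p)[1/p]$. We determine, in terms of their filtered $(\phi,N)$-modules, which de Rham representations of $G_K$ are subquotients of a fibre of a de Rham local system defined over a finite extension of $\Qp$. When no two Hodge--Tate weights are consecutive, they are the ones whose Hodge filtration is locally analytic for the action of Frobenius.

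We deduce that the crystalline representations of $G_K$ with given isocrystal and given weights all come from geometry if and only if the weights differ by at most $1$. We give an explicit irreducible crystalline representation of dimension $2$ that is not a subquotient of the cohomology of any variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $k$ be an algebraic closure of $\FF_p$, let $K_0=W(k)[1/p]$ and let $\sigma$ be the Frobenius of $K_0$. Except in Theorem D and \S\ref{finite}, the field $K$ is a finite extension of $K_0$. We write $G_K$ for its absolute Galois group.

\subsection*{Representations coming from geometry}
By the theorem of Colmez and Fontaine \cite{CF}, of which Berger \cite{Be} gave a proof using $p$-adic differential equations, every admissible filtered $(\phi,N)$-module is attached to a $p$-adic representation. These modules were introduced to describe the cohomology of algebraic varieties, and one would like to know which of them occur there.

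We say that a $p$-adic representation of $G_K$ \emph{comes from geometry} if it can be obtained from the groups $H^i_{\text{\'et}}(X_{\overline K},\Qp)$, with $X$ separated of finite type over $K$, by taking direct sums, tensor products, duals and subquotients. Such a representation is de Rham. Over a finite residue field, the eigenvalues of its Frobenius must also be Weil numbers. Over $k$ there is no condition of this kind.

Fix a $\phi$-module $D$ over $K_0$ of dimension $d$ and integers $k_1\leq\cdots\leq k_d$. Let $\Fl$ be the variety of filtrations of $D$ with these weights. The admissible filtrations form an open subset $\Fl(K)^{\adm}$ of $\Fl(K)$, which we assume to be nonempty. Each $y\in\Fl(K)^{\adm}$ gives a crystalline representation $V_y$.

\begin{thA}
The representations $V_y$ all come from geometry if and only if $k_d-k_1\leq 1$. If $k_d-k_1\geq 2$, then the set of $y$ such that $V_y$ comes from geometry is meagre in $\Fl(K)^{\adm}$.
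\end{thA}

The case $k_d-k_1\leq1$ is a well-known consequence of the theories of Honda--Tate and Serre--Tate. In the other case the obstruction is Griffiths transversality, as it is for Hodge structures over $\mathbf C$ (see \cite{Kr} for explicit examples there). It is a common expectation that transversality should play the same role $p$-adically. The complex argument does not carry over directly, however. A Hodge structure has countably many subobjects, whereas the subquotients of a local Galois representation move in continuous families, and along such a family transversality can fail. Our main result describes what remains of it.

\subsection*{Arithmetic representations}
We say that a representation $V$ of $G_K$ is \emph{arithmetic} if, after a finite extension of $K$, it is a subquotient of the fibre at a $K$-point of a de Rham local system on a smooth rigid space over a \emph{finite} extension of $\Qp$. Representations coming from geometry are arithmetic.

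Choose $u\in W(k)$ such that $\sigma(u)=u+1$. By the Dieudonn\'e--Manin theorem, the flag varieties of a $(\phi,N)$-module over $K_0$ have canonical models over a finite extension of $\Qp$. Since de Rham representations are potentially semistable, the following theorem applies to all of them.

\begin{thB}
A semistable representation $V$ of $G_K$ is arithmetic if and only if the filtration of $\dst(V)$ can be written $Y(u,t_1,\dots,t_r)$, where:
\begin{enumerate}
\item $Y$ is an analytic map from a polydisc to the flag variety, defined over a finite extension of $\Qp$;
\item $Y$ satisfies Griffiths transversality in the last $r$ variables;
\item $(u,t_1,\dots,t_r)$ is a point of the polydisc with values in $\overline K$.
\end{enumerate}
\end{thB}

Thus transversality can fail in one direction, that of the Frobenius conjugates of $V$, and in that direction it can fail arbitrarily.

Let $K^{\la}$ be the set of $x\in K$ such that $n\mapsto\sigma^n(x)$ is a $p$-adic analytic function of $n$, for $n$ sufficiently divisible (see \S\ref{locan}).

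\begin{thC}
Let $V$ be a semistable representation of $G_K$, no two of whose weights differ by exactly $1$. Then $V$ is arithmetic if and only if the filtration of $\dst(V)$ has its coordinates in $K^{\la}$.
\end{thC}

For example, let $\ell\neq p$ be a prime, let $a_n\in k$ have degree $\ell^n$ over $\FF_p$, and let $z=\sum_{n\geq0}p^n[a_n]$. Consider the filtered $\phi$-module with basis $e_1,e_2$ and weights $0$ and $2$ given by
\[
\phi(e_1)=pe_1,\qquad \phi(e_2)=pe_2,\qquad \fil^1=\fil^2=K\cdot(e_1+ze_2).
\]
It defines an irreducible crystalline representation that does not come from geometry, even after a finite extension of $K$.

The necessity in Theorem B rests on the Riemann--Hilbert functor of Liu and Zhu \cite{LZ} and on Shimizu's monodromy theorem \cite{Sh}. The idea of reading the variation of local Galois representations on a period map, up to the centralizer of Frobenius, comes from Lawrence and Venkatesh \cite{LV}; Betts and Stix \cite{BS} use it without assuming good reduction. The description of $K^{\la}$ by power series is modelled on Berger and Colmez \cite{BC}. For the sufficiency, we make an arbitrary family of filtrations transversal by passing to jets, and then choose a Frobenius on the space of jets that makes it admissible.

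\subsection*{Finite residue fields}
Over a finite extension of $\Qp$, one may ask whether every de Rham representation whose Frobenius is semisimple, with Weil numbers as eigenvalues, comes from geometry. \emph{We do not settle this question.} Our method gives only the following lower bound for the size of the varieties that would be needed.

\begin{thD}
Let $K$ be a finite extension of $\Qp$, let $D$ and $\Fl$ be as above relative to $K$, and let $c$ be the number of pairs $(a,b)$ such that $k_a-k_b\geq2$. For $y\in\Fl(K)^{\adm}$ outside a set of measure zero, if $V_y$ is a subquotient of $H^i_{\text{\'et}}(X_{\overline K},\Qp)(j)$, then
\[
\dim H^i_{\text{\'et}}(X_{\overline K},\Qp)\geq\sqrt{c\,[K:\Qp]}.
\]
\end{thD}

\section{Reminders and complements}\label{secI}

A \emph{form} of $K$ is a subfield $F\subset K$, finite over $\Qp$, such that $K=F\cdot K_0$. Forms exist by Krasner's lemma. Any two are contained in a third, and their union is dense in $K$. To \emph{enlarge} $F$ means to replace it by a larger form, and to extend scalars in all objects defined over $F$.

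Let $F_0=F\cap K_0$ and $f=[F_0:\Qp]$, so that $K=F\otimes_{F_0}K_0$. The group $\Sigma_F=\{1\otimes\sigma^n,\ n\in f\widehat{\ZZ}\}$ acts continuously on $K$, with fixed field $F$. Enlarging $F$ replaces $\Sigma_F$ by an open subgroup, and every open subgroup is obtained in this way. Let $\nu:\Sigma_F\to\Zp$ send $1\otimes\sigma^n$ to the $p$-component of $n$. We have
\[
g(u)=u+\nu(g)\qquad\text{for } g\in\Sigma_F .
\]
In particular $u$ has an infinite orbit, so it is transcendental over $\Qp$. The same notation applies to any finite extension $L$ of $K$.

A \emph{polydisc over $F$} is a closed polydisc with centre in $F^r$ and radii in $p^{\ZZ}$. If $\Omega$ is a rigid space over $F$, then $\Omega(K)$ is the set of rational points of $\Omega_K$.

\subsection{Locally analytic elements}\label{locan}

\begin{defi}
An element $x\in K$ is \emph{locally analytic} if there are a form $F$ and a series $h\in K[\![T]\!]$, converging on a closed disc $|T|\leq\rho$ that contains $\nu(\Sigma_F)$, such that $g(x)=h(\nu(g))$ for all $g\in\Sigma_F$. We write $K^{\la}$ for the set of these elements.
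\end{defi}

If $L/K$ is finite, then $L^{\la}\cap K=K^{\la}$. Indeed, a form of $K$ is contained in a form of $L$, and a series that takes its values in $K$ on an open subgroup of $\Zp$ has its coefficients in $K$.

\begin{lemm}\label{series}
An element $x\in K$ is locally analytic if and only if $x=\theta(u)$, where $\theta$ is an analytic function, defined over a form $F$, on a disc over $F$ that contains $u$.
\end{lemm}

\begin{proof}
If $x=\theta(u)$, then $g(x)=\theta(u+\nu(g))$, so $x\in K^{\la}$.

Conversely, let $h$ and $\rho$ be as in the definition. After enlarging $F$, we can assume that $\rho\in p^{\ZZ}$ and that there is $u_0\in F$ with $|u-u_0|\leq\rho$. Put $\theta(S)=h(S-u)$. This is an analytic function on the disc $|S-u_0|\leq\rho$, and $\theta(u)=x$.

Let $\Sigma_F$ act on the coefficients of power series. For $g,g'\in\Sigma_F$ we have $g(h)(\nu(g'))=gg'(x)=h(\nu(g)+\nu(g'))$, and hence $g(h)(T)=h(T+\nu(g))$. It follows that $g(\theta)=\theta$, so the expansion of $\theta$ in powers of $S-u_0$ has coefficients in $F$.
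\end{proof}

The next lemma provides charts defined over a form around points that need not be algebraic over $\Qp$.

\begin{lemm}\label{chart}
Let $\Omega$ be a smooth rigid space over a form $F$ and let $z\in\Omega(K)$. Let $w=(w_1,\dots,w_r)$ be functions on $\Omega$ whose differentials form a basis at $z$. After enlarging $F$, there is an affinoid open $U\subset\Omega$, with $z\in U(K)$, that $w$ identifies with a polydisc over $F$. One can take $U_K$ inside any given neighbourhood of $z$ in $\Omega_K$.
\end{lemm}

\begin{proof}
We can assume that $\Omega$ is affinoid and that $w$ is \'etale. By the inverse function theorem over $K$, the map $w$ has a section $e:P\to\Omega_K$ through $z$ on every small enough polydisc $P$ centred at $w(z)$. After enlarging $F$, this polydisc also has a centre in $F^r$.

For $g\in\Sigma_F$, the conjugate $g(e)$ is then a section of $w$ on $P$ passing through $g(z)$. If $g$ is close to $1$, then $g(z)$ lies in the open set $e(P)$. The two sections therefore agree at one point, and so they are equal. Hence $e$ is fixed by an open subgroup of $\Sigma_F$, and is defined over a larger form.
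\end{proof}

\subsection{Filtered $(\phi,N)$-modules and flag varieties}\label{filt}

We use the definitions of \cite[\S4]{Fo}. The \emph{weights} of a filtered module are the jumps of its filtration, counted with multiplicity. A filtered $(\phi,N)$-module $D$ is \emph{admissible} if $t_H(D)=t_N(D)$ and $t_H(D')\leq t_N(D')$ for every sub-$(\phi,N)$-module $D'$. An extension of admissible modules is admissible. The functor $\dst$ is an exact equivalence from semistable representations to admissible modules \cite{CF,Be}.

Let $D$ be a $(\phi,N)$-module over $K_0$ and let $h$ be a common denominator of its slopes. By the Dieudonn\'e--Manin theorem,
\[
D_0=\bigoplus_{a\in\ZZ}D^{\phi^h=p^a}
\]
is a $\QQ_{p^h}$-structure on $D$. It is stable under $\phi$ and $N$, and replacing $h$ by a multiple only extends scalars. We always assume that our forms $F$ contain $\QQ_{p^h}$, and we put $D_F=F\otimes_{\QQ_{p^h}}D_0$.

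Morphisms of $\phi$-modules respect these structures. Since $\phi$-modules over $K_0$ are semisimple, \emph{every $\phi$-stable subspace of $D$ is defined over $\QQ_{p^h}$}.

Given weights $k_1\leq\cdots\leq k_d$, let $\Fl$ be the corresponding flag variety of $D_0$. It is covered by finitely many affine spaces over $\QQ_{p^h}$. The \emph{coordinates} of a filtration are its coordinates in one of these.

\begin{lemm}\label{open}
The set $\Fl(K)^{\adm}$ is open in $\Fl(K)$.
\end{lemm}

\begin{proof}
The sub-$(\phi,N)$-modules $D'$ form a closed subset of the $\QQ_{p^h}$-points of the Grassmannians of $D_0$, hence a compact set. On this set $t_N$ is locally constant. The function $(y,D')\mapsto t_H(D')$ is upper semicontinuous. So the set of $y$ for which some $D'$ satisfies $t_H(D')>t_N(D')$ is closed.
\end{proof}

A morphism $Y$ from a smooth rigid space $\Omega$ over $F$ to $\Fl$ is the same as a filtration of $D_F\otimes\OO_\Omega$ by subbundles $Y^i$. We say that $Y$ is \emph{transversal} if $\partial(Y^i)\subset Y^{i-1}$ for all $i$ and all local vector fields $\partial$. This means that the differential of $Y$ takes its values in the \emph{horizontal} subbundle $\fil^{-1}\on{End}(D)/\fil^0\on{End}(D)$ of the tangent bundle of $\Fl$. The codimension of this subbundle is
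\[
c=\#\{(a,b),\ k_a-k_b\geq2\}.
\]

\subsection{De Rham local systems}\label{locsys}

Let $E$ be a complete discretely valued extension of $\Qp$ with perfect residue field, and let $S$ be a smooth rigid space over $E$. To a de Rham $\Zp$-local system $\LL$ on $S$ is attached a filtered vector bundle with integrable connection $\ddR(\LL)$. It satisfies Griffiths transversality, and its formation commutes with pullback and with extension of $E$ \cite{Sc,LZ}. If $S$ is connected, a $\Zp$-local system is de Rham as soon as its fibre at one classical point is \cite{LZ}.

We use Shimizu's theorem \cite{Sh} in the following form. The branch of the logarithm is fixed by $\log p=0$.

\begin{theo}\label{shimizu}
Let $\LL$ be a de Rham $\Zp$-local system on $S$ and let $x\in S(E)$. After a finite extension of $E$, the restriction of $\LL$ to any small enough polydisc $U$ around $x$ is horizontal semistable. In particular, there is a $(\phi,N)$-module $\DD$, canonically attached to $(U,\LL)$, with the following properties:
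\begin{enumerate}
\item $\DD\otimes\OO_U$, with its trivial connection, is identified with $\ddR(\LL)|_U$;
\item for every $t\in U(E)$, this identifies $\dst(\LL_t[1/p])$ with $\DD$ endowed with the filtration of $\ddR(\LL)$ at $t$.
\end{enumerate}
\end{theo}

In the other direction, admissibility spreads out from a point. This is a standard consequence of the work of Kedlaya and Liu, and we recall why.

\begin{prop}\label{spread}
Let $F$ be a form of $K$, let $M$ be a $(\phi,N)$-module over $F_0$, and let $\Omega$ be a smooth rigid space over $F$. Suppose given a transversal filtration of $M_F\otimes\OO_\Omega$ by subbundles, and a point $z\in\Omega(K)$ at which the resulting filtered module $M_z$ over $K$ is admissible. Then there are an open subspace $S\subset\Omega$ with $z\in S(K)$, and a de Rham $\Zp$-local system $\LL$ on $S$, such that $\dst(\LL_z[1/p])=M_z$.
\end{prop}

\begin{proof}
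By \cite[Theorem 7.6]{Sc}, transversality implies that the sheaf $\fil^0(M_F\otimes\OO\bdR)^{\nabla=0}$ is a $\bdR^+$-local system on the pro-\'etale site of $\Omega$. It is a lattice in $M_F\otimes\bdR$. Use it to modify at infinity the equivariant vector bundle attached to $(M,\phi,N)$ on the Fargues--Fontaine curve \cite[Chapter 10]{FF}. This gives a family of vector bundles parametrized by $\Omega$.

Its fibre at $z$ is the bundle attached to $M_z$, which corresponds to the $(\phi,\Gamma_K)$-module $\mathcal M(M_z)$ of \cite{Be}. Since $M_z$ is admissible, this fibre is semistable of slope $0$ \cite[Th\'eor\`eme B]{Be}, and its global sections form the representation attached to $M_z$.

By \cite[\S\S7.3, 8.4, 8.7]{KL}, the locus where the family is semistable of slope $0$ is open. On this locus the family comes from a $\Qp$-local system, which locally has a $\Zp$-lattice. This local system is de Rham by construction.
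\end{proof}

\begin{defi}\label{arith}
A $p$-adic representation $V$ of $G_K$ is \emph{arithmetic} if there are a finite extension $L/K$, a form $F$ of $L$, a smooth rigid space $S$ over $F$, a de Rham $\Zp$-local system $\LL$ on $S$ and a point $x\in S(L)$, such that $V|_{G_L}$ is a subquotient of $\LL_x[1/p]$.
\end{defi}

Taking products of the spaces $S$ shows that arithmetic representations are stable under direct sums and tensor products. They are also stable under duals, Tate twists and subquotients.

\section{The filtrations of arithmetic representations}\label{secII}

In this chapter we prove that the condition of Theorem B is necessary. We show first that it passes to subquotients, and then that the fibres of local systems satisfy it.

\subsection{Presentations}\label{pres}

Let $D$ be a $(\phi,N)$-module over $K_0$ and let $y\in\Fl(K)$.

\begin{defi}\label{defpres}
A \emph{presentation} of $y$ consists of a finite extension $L/K$, a form $F$ of $L$, a smooth rigid space $\Omega$ over $F$, a function $s\in\OO(\Omega)$, a morphism $Y:\Omega\to\Fl$ over $F$ and a point $z\in\Omega(L)$, such that:
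\begin{enumerate}
\item $ds$ vanishes nowhere;
\item $\partial(Y^i)\subset Y^{i-1}$ for every local vector field $\partial$ with $\partial(s)=0$;
\item $s(z)=u$ and $Y(z)=y$.
\end{enumerate}
We say that $y$ is \emph{presentable} if it has a presentation.
\end{defi}

By Lemma \ref{chart}, we can always take for $\Omega$ a polydisc whose first coordinate is $s$. So being presentable is the condition of Theorem B.

Condition (2) says that the differential of $Y$ maps the kernel of $ds$ to the horizontal subbundle. It is therefore preserved by restriction to a smooth subspace on which $ds$ does not vanish.

\begin{lemm}\label{generic}
A presentable filtration has a presentation in which $\Omega$ is a polydisc and the evaluation map $\OO(\Omega)\to L$ at $z$ is injective.
\end{lemm}

We call such a presentation \emph{generic}.

\begin{proof}
Choose a presentation by a polydisc of the smallest possible dimension. Let $\mathfrak p$ be the kernel of evaluation at $z$, and let $Z$ be the closed subspace defined by this prime ideal. Let $Z^\circ$ be the Zariski open subset of $Z$ where $Z$ is smooth and $ds\neq0$.

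We claim that $Z^\circ$ is nonempty. Otherwise $ds$ vanishes on the smooth locus of $Z$. Take a classical point of this locus, and let $P\in F[T]$ be the minimal polynomial of the value of $s$ there. The function $P(s)$ vanishes at this point and has zero differential near it, so it is zero in the completed local ring. As $\OO(Z)$ is a domain, we get $P(s)\in\mathfrak p$. This means that $P(u)=0$, which is impossible.

No nonzero function on $Z$ vanishes at $z$, so $z\in Z^\circ(L)$. Hence $Z^\circ$ gives a presentation of $y$. By minimality $\dim Z=\dim\Omega$, so $\mathfrak p=0$.
\end{proof}

\begin{prop}\label{subq}
Let $D'$ be a sub-$(\phi,N)$-module of $D$. If $y$ is presentable, then so are the filtrations that it induces on $D'$ and on $D/D'$.
\end{prop}

\begin{proof}
Take a generic presentation of $y$. By \S\ref{filt}, the subspace $D'$ is defined over $F$, so we have maps of vector bundles
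\[
Y^i\longrightarrow(D/D')_F\otimes\OO_\Omega .
\]
A minor of one of these maps that vanishes at $z$ vanishes identically. The maps therefore have constant rank on a Zariski open subset of $\Omega$ that contains $z$. On this subset their kernels and images are subbundles, whose formation commutes with specialization at $z$. Since $D'$ is a constant subspace, the kernels and the images inherit condition (2) from the $Y^i$.
\end{proof}

\subsection{Fibres of local systems}\label{fibres}

The module $\DD$ of Theorem \ref{shimizu} will carry two rational structures, one from the local system and one from the Dieudonn\'e--Manin theorem. The element $u$ appears when we compare them.

\begin{prop}\label{fibre}
Let $L$, $F$, $S$, $\LL$ and $x$ be as in Definition \ref{arith}. After a finite extension of $L$, the representation $\LL_x[1/p]$ is semistable and the filtration of $\dst(\LL_x[1/p])$ is presentable.
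\end{prop}

\begin{proof}
Apply Theorem \ref{shimizu} to $S_L$ and $x$, and then Lemma \ref{chart}. After enlarging $L$ and $F$, we get a polydisc $U\subset S$ over $F$, with $x\in U(L)$, such that $\LL$ is horizontal semistable on $U_L$. Let $\DD$ be the corresponding $(\phi,N)$-module over $K_0$, and let $\mathcal H$ be the $\OO(U)$-module of sections of $\ddR(\LL)$. Then $\DD_L$ is the space of horizontal sections of $\mathcal H\,\widehat\otimes_FL$.

Each $g\in\Sigma_F$ is an automorphism of the pair $(U_L,\LL)$. By transport of structure, its action $g^{\mathrm{nat}}=1\otimes g$ on $\mathcal H\,\widehat\otimes_FL$ preserves $\DD$ and commutes with $\phi$. The group $\Sigma_F$ also acts on $\DD_L=\DD_F\otimes_FL$ through the second factor; call this action $g^{\mathrm{can}}$. It too preserves $\DD$ and commutes with $\phi$. We can therefore write
\[
g^{\mathrm{nat}}=\gamma(g)\circ g^{\mathrm{can}},\qquad\gamma(g)\in\on{End}_\phi(\DD)^\times .
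\]
The elements of $\on{End}_\phi(\DD)$ are defined over $F$, so they commute with the maps $g^{\mathrm{can}}$. Hence $\gamma$ is a continuous homomorphism from $\Sigma_F$ to the group of units of a finite-dimensional $\Qp$-algebra. After enlarging $F$, there is $A\in\on{End}_\phi(\DD)$ such that $\gamma(g)=\exp(\nu(g)A)$.

Choose $\rho\in p^{\ZZ}$ such that $\exp(TA)$ converges for $|T|\leq\rho$. Enlarge $F$ once more, so that there is $u_0\in F$ with $|u-u_0|\leq\rho$. Put $P=\exp(-(u-u_0)A)$. For $v\in\DD_F$ and $g\in\Sigma_F$, we have
\[
g^{\mathrm{nat}}(Pv)=\exp(\nu(g)A)\exp\bigl(-(u+\nu(g)-u_0)A\bigr)v=Pv .
\]
Thus $P$ maps $\DD_F$ to horizontal sections of $\mathcal H$. The resulting map $\DD_F\otimes\OO(U)\to\mathcal H$ is an isomorphism, because it becomes one over $L$.

Pulling back the filtration of $\mathcal H$ gives a transversal morphism $\Phi$, defined over $F$, from $U$ to a flag variety of $\DD_F$. The filtration of $\dst(\LL_x[1/p])$ is $P\cdot\Phi(x)$. Let $\Omega$ be the product of the disc $|s-u_0|\leq\rho$ with $U$, and put
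\[
Y(s,t)=\exp(-(s-u_0)A)\cdot\Phi(t),\qquad z=(u,x).
\]
This is the required presentation.
\end{proof}

\begin{theo}\label{necessary}
If $V$ is a semistable arithmetic representation of $G_K$, then the filtration of $\dst(V)$ is presentable.
\end{theo}

\begin{proof}
Since $\dst$ is exact, the filtered module of $V|_{G_L}$ is obtained from that of $\LL_x[1/p]$ by passing to a submodule and then to a quotient, each with the induced filtration. It remains to apply Propositions \ref{fibre} and \ref{subq}.
\end{proof}

\section{Construction of local systems}\label{secIII}

In this chapter we prove the converse of Theorem \ref{necessary}. From a presentation we build a family of filtrations that is transversal in all directions, and whose fibre at $z$ is admissible and has the given module as a subquotient.

Let $V$ be a semistable representation of $G_K$, let $D=\dst(V)$, and assume that the filtration $y$ of $D$ is presentable. After a Tate twist, the weights $k_a$ lie in $[0,m]$ for some $m\geq1$. Take a presentation in which $\Omega$ is a polydisc with coordinates $(s,t)=(s,t_1,\dots,t_r)$, and put $\OO=\OO(\Omega)$. After shrinking $\Omega$, there is a basis $v_1,\dots,v_d$ of $D_F\otimes\OO$ such that $Y^i$ is spanned by the $v_a$ with $k_a\geq i$.

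\subsection{The filtration on jets}\label{jets}

Let $X_1$ and $X_2$ be two variables. Put
\[
\widehat\OO=\OO[\![X_1-s,X_2-1]\!],\qquad\mm=(X_1-s,X_2-1),\qquad\xi=X_1/X_2 .
\]
Since $\xi-s\in\mm$, Taylor's formula defines elements $v_a(\xi,t)$ of $D_F\otimes\widehat\OO$. They are congruent to the $v_a$ modulo $\mm$, so they form a basis. With the convention that $\mm^j=\widehat\OO$ for $j\leq0$, put
\[
J^i=\bigoplus_{a=1}^d\mm^{i-k_a}\cdot v_a(\xi,t).
\]
The derivations $\partial_s$ and $\partial_{t_j}$ of $\OO$ extend uniquely to $\mm$-adically continuous derivations of $\widehat\OO$ that kill $X_1$ and $X_2$.

\begin{lemm}\label{jettrans}
We have $\partial_s(J^i)\subset J^{i-1}$ and $\partial_{t_j}(J^i)\subset J^{i-1}$.
\end{lemm}

\begin{proof}
The derivation $\partial_s$ kills $v_a(\xi,t)$ and maps $\mm^n$ to $\mm^{n-1}$, which gives the first inclusion. The derivation $\partial_{t_j}$ preserves $\mm^n$. By condition (2) of Definition \ref{defpres}, it maps $v_a(\xi,t)$ to an $\widehat\OO$-linear combination of the $v_b(\xi,t)$ with $k_b\geq k_a-1$. This gives the second.
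\end{proof}

Let $M$ be the space of polynomials in $X_1$ and $X_2$ of total degree $\leq m$ with coefficients in $F_0\otimes_{\QQ_{p^h}}D_0$. The $\OO$-module $M_F\otimes\OO$ is contained in $D_F\otimes\widehat\OO$, and it maps isomorphically onto $D_F\otimes\widehat\OO/\mm^{m+1}$. Define
\[
\fil^i(M_F\otimes\OO)=
\begin{cases}
(M_F\otimes\OO)\cap J^i&\text{if }i\leq m,\\
0&\text{if }i>m.
\end{cases}
\]

\begin{prop}\label{family}
This is a transversal filtration of $M_F\otimes\OO$ by subbundles.
\end{prop}

\begin{proof}
Since $k_a\geq0$, the module $J^i$ contains $D_F\otimes\mm^{m+1}$ when $i\leq m$. So $\fil^i$ corresponds to the image of $J^i$ in $D_F\otimes\widehat\OO/\mm^{m+1}$, which is a direct summand as an $\OO$-module. Transversality follows from Lemma \ref{jettrans}, because $M_F\otimes\OO$ is stable under $\partial_s$ and the $\partial_{t_j}$.
\end{proof}

\subsection{The Frobenius on jets}\label{frob}

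Write $M=\bigoplus_{n=0}^mM_n$, where $M_n$ consists of the homogeneous polynomials of degree $n$. We keep the given Frobenius on $M_0$, and we put an ordinary Frobenius on the other pieces.

The $\QQ_{p^h}$-points of a flag variety are Zariski dense. We can therefore choose a basis $e_1,\dots,e_d$ of $D_0$ such that, for each $i$, the $e_a$ with $k_a<i$ span a complement of $y^i$. Put $\phi_0=\phi$. For $1\leq n\leq m$, let $\phi_n$ be the $\sigma$-semilinear map on $D$ defined by
\[
\phi_n(e_a)=p^{\min(k_a+n,\,m)}\,e_a .
\]
Let $D(n)$ be the following filtered $(\phi,N)$-module over $L$. Its underlying space is $D$ and its Frobenius is $\phi_n$. Its monodromy operator is $N$ if $n=0$, and zero otherwise. Its filtration is the one for which the $v_a(z)$ form an adapted basis with weights $\min(k_a+n,m)$.

\begin{lemm}\label{pieces}
Each $D(n)$ is admissible, and $D(0)=\dst(V|_{G_L})$.
\end{lemm}

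\begin{proof}
The second assertion holds because $k_a\leq m$. Suppose that $n\geq1$. The span of the $e_a$ with $k_a<i$ is stable under $\phi_n$. By the choice of the $e_a$, the graded pieces of this flag each have a single weight $\min(i+n,m)$, and this weight is also their slope. So $D(n)$ is a successive extension of admissible modules.
\end{proof}

We make $M$ into a $(\phi,N)$-module over $F_0$ as follows. The operator $N$ is the given one on $M_0$, and is zero on the other $M_n$. The Frobenius is
\[
\phi(v\cdot X_1^jX_2^l)=\phi_{j+l}(v)\cdot(X_1+X_2)^jX_2^l .
\]

\begin{prop}\label{admfibre}
The filtered $(\phi,N)$-module $M_z$ over $L$ has a flag of sub-$(\phi,N)$-modules whose graded pieces, with the induced filtrations, are the $D(j+l)$ for $j,l\geq0$ and $j+l\leq m$.
\end{prop}

\begin{proof}
Over $K_0$, put $X=X_1-uX_2$. Since $\sigma(u)=u+1$, we have
\[
(X_1+X_2)-\sigma(u)X_2=X,
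\]
and hence $\phi(v\cdot X^jX_2^l)=\phi_{j+l}(v)\cdot X^jX_2^l$ for $v\in D$.

Order the pairs $(j,l)$ with $j+l\leq m$ by declaring that $(j',l')\preceq(j,l)$ if $j'>j$, or if $j'=j$ and $l'\leq l$. The subspaces
\[
M_{j,l}=\bigoplus_{(j',l')\preceq(j,l)}D\cdot X^{j'}X_2^{l'}
\]
form a flag in $K_0\otimes_{F_0}M$ that is stable under $\phi$ and $N$. Its graded piece of index $(j,l)$ is the $(\phi,N)$-module underlying $D(j+l)$. It remains to compute the filtrations.

At the point $z$ we have $s=u$. So $\widehat\OO$ specializes to $L[\![X,X_2-1]\!]$, the ideal $\mm$ to $(X,X_2-1)$, and $\xi$ to $u+X/X_2$. In particular $v_a(\xi,t)$ specializes to a series congruent to $v_a(z)$ modulo $X$.

For $j+l\leq m$, let $w_{a,j,l}\in M_L$ be the truncation in total degree $\leq m$ of the specialization of $X^j(X_2-1)^lv_a(\xi,t)$, viewed as a series in $X$ and $X_2-1$. By the definition of $\fil^i$, the $w_{a,j,l}$ form a basis of $M_L$ adapted to the filtration, and $w_{a,j,l}$ has weight $\min(k_a+j+l,m)$. Moreover
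\[
w_{a,j,l}\equiv v_a(z)\cdot X^j(X_2-1)^l\pmod{X^{j+1}} .
\]
It follows that $L\otimes M_{j,l}$ is spanned by the $w_{a,j',l'}$ with $(j',l')\preceq(j,l)$. It also follows that the image of $w_{a,j,l}$ in the graded piece of index $(j,l)$ is $v_a(z)\cdot X^jX_2^l$. The filtration induced on this piece is therefore that of $D(j+l)$.
\end{proof}

\begin{theo}\label{main}
A semistable representation $V$ of $G_K$ is arithmetic if and only if the filtration of $\dst(V)$ is presentable.
\end{theo}

\begin{proof}
One direction is Theorem \ref{necessary}. For the other, Proposition \ref{admfibre} and Lemma \ref{pieces} show that $M_z$ and all the $M_{j,l}$ are admissible. The graded piece of index $(0,0)$ is $\dst(V|_{G_L})$, so $V|_{G_L}$ is a subquotient of the representation attached to $M_z$. By Propositions \ref{family} and \ref{spread}, this representation is the fibre at $z$ of a de Rham local system on an open subspace of $\Omega$.
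\end{proof}

This is Theorem B. The following corollary is Theorem C.

\begin{coro}\label{gaps}
Assume that no two weights of the semistable representation $V$ differ by exactly $1$. Then $V$ is arithmetic if and only if the filtration of $\dst(V)$ has its coordinates in $K^{\la}$.
\end{coro}

\begin{proof}
The hypothesis says that the horizontal subbundle of $\Fl$ is zero. So in a presentation by a polydisc, the map $Y(s,t)$ does not depend on $t$. A filtration is therefore presentable exactly when it equals $Y(u)$, for an analytic map $Y$ from a disc to $\Fl$ defined over a form of some finite extension $L$ of $K$. By Lemma \ref{series}, this holds if and only if its coordinates lie in $L^{\la}\cap K=K^{\la}$.
\end{proof}

\section{Applications to representations coming from geometry}\label{secIV}

In this chapter we prove Theorems A and D and give some examples.

\subsection{Representations that do not come from geometry}\label{nongeom}

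\begin{prop}\label{geomarith}
A representation of $G_K$ that comes from geometry is arithmetic.
\end{prop}

\begin{proof}
It is enough to treat $H^i_{\text{\'et}}(X_{\overline K},\Qp)$. The variety $X$ is defined over a finitely generated subfield of $K$. So it is the fibre of a morphism $\pi:\mathcal X\to S$ of $\QQ$-varieties at a point $x\in S(K)$ lying over the generic point of $S$.

After shrinking $S$, we can assume that $S$ is smooth and that $R^i\pi_*\Zp$ is lisse and commutes with base change \cite[Th.\ finitude]{SGA}. Let $\LL$ be its quotient by torsion, viewed on the rigid space attached to $S_F$, where $F$ is a form of $K$. Its fibres at classical points are de Rham, by the comparison theorem for arbitrary varieties \cite{Bei}. So $\LL$ is de Rham by \cite{LZ}, and $\LL_x[1/p]=H^i_{\text{\'et}}(X_{\overline K},\Qp)$.
\end{proof}

\begin{exem}
Let $\ell\neq p$, let $a_n\in k$ have degree $\ell^n$, and let $z=\sum p^n[a_n]$. A locally analytic element is fixed by the kernel of $\nu$ in some $\Sigma_F$. This kernel contains an element $\sigma^e$ such that the $\ell$-component of $e$ is nonzero, and such an element moves $a_n$ for large $n$. Hence $z\notin K^{\la}$. By Corollary \ref{gaps} and Proposition \ref{geomarith}, the following representations do not come from geometry, over $K$ or over any finite extension of $K$.
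\begin{enumerate}
\item The representation with weights $0$ and $2$ given by $\phi(e_i)=pe_i$ and $\fil^2=K\cdot(e_1+ze_2)$. The $\phi$-stable lines are those defined over $\Qp$, and each has $t_H=0$ and $t_N=1$. So the module is admissible and the representation is irreducible.
\item For $n\geq2$, the representation with weights $-n$ and $0$ given by $\phi(e_1)=e_1$, $\phi(e_2)=p^{-n}e_2$ and $\fil^0=K\cdot(e_1+ze_2)$. It is a crystalline extension of $\Qp$ by $\Qp(n)$, so its composition factors do come from geometry.
\end{enumerate}
\end{exem}

\begin{theo}\label{meagre}
Let $D$ be a $(\phi,N)$-module over $K_0$. If $k_d-k_1\geq2$, then the presentable filtrations form a meagre subset of $\Fl(K)$.
\end{theo}

\begin{proof}
Let $n=\dim\Fl$. We work in one of the affine charts, and we write $y=(y_1,\dots,y_n)$.

Suppose that $y$ is presentable, and take a generic presentation. Let $Y_1,\dots,Y_n$ be the coordinates of $Y$; they are defined on a Zariski open subset of $\Omega$ containing $z$. On the kernel of $ds$, the differential of $Y$ has rank at most $n-c<n$. After renumbering, there is therefore an $r<n$ such that, at $z$, the forms $ds,dY_1,\dots,dY_r$ are independent and their span contains $dY_n$.

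The form $ds\wedge dY_1\wedge\cdots\wedge dY_r\wedge dY_n$ vanishes at $z$. Since the presentation is generic, it vanishes identically. Complete $s,Y_1,\dots,Y_r$ to a system of coordinates at $z$, and apply Lemma \ref{chart}. On the resulting polydisc, $Y_n$ depends only on $s,Y_1,\dots,Y_r$. Thus
\[
y_n=\theta(u,y_1,\dots,y_r),
\]
where $\theta$ is an analytic function, with coefficients in $F$, on a polydisc $P$ over $F$. After enlarging $F$ we can move the centre of $P$, so that $(u,y_1,\dots,y_r)$ lies in the concentric polydisc $P'$ whose radii are $p$ times smaller.

Now fix the chart, the numbering, the integer $r$, the finite extension $F\subset\overline K$ of $\Qp$, the polydiscs $P'\subset P$, and an integer $b$. We can take the centre of $P$ in a fixed countable dense subset of $F^{r+1}$, so there are countably many choices in all.

Let $\mathcal C$ be the set of analytic functions on $P$ with coefficients in $F$ and sup norm $\leq p^b$. Since $F$ is locally compact, $\mathcal C$ is compact for the topology of uniform convergence on $P'$. Let $\mathcal E$ be the set of $y\in K^n$ such that $(u,y_1,\dots,y_r)\in P'$ and $y_n=\theta(u,y_1,\dots,y_r)$ for some $\theta\in\mathcal C$.

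By compactness of $\mathcal C$, the set $\mathcal E$ is closed, and it meets each line parallel to the last axis in a compact set. As $k$ is infinite, a compact subset of $K$ contains no ball. So $\mathcal E$ has empty interior. We have shown above that these countably many sets $\mathcal E$ cover the presentable filtrations.
\end{proof}

\subsection{Weights that differ by at most one}\label{minus}

The following proposition is well known, and we recall its proof.

\begin{prop}\label{abel}
A crystalline representation $V$ of $G_K$ whose weights differ by at most $1$ comes from geometry.
\end{prop}

\begin{proof}
After a Tate twist, $V$ is the rational Tate module of a $p$-divisible group $H$ over $\OO_K$ \cite[Corollary 2.2.6]{Ki}. The Newton polygon of $H_k\times H_k^\vee$ is symmetric. By Honda--Tate theory \cite{Ta}, there is an abelian variety $A_0$ over $k$ whose $p$-divisible group is isogenous to $H_k\times H_k^\vee$.

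Over $k$, an isocrystal with a nondegenerate alternating pairing is determined up to similitude by its Newton polygon \cite{RR}. After replacing $A_0$ by an isogenous variety, we can therefore assume that $A_0[p^\infty]=H_k\times H_k^\vee$, and that some polarization of $A_0$ induces a $\Zp$-multiple of the standard alternating pairing.

This pairing lifts to $H\times H^\vee$. By the theorem of Serre and Tate and Grothendieck's existence theorem, $A_0$ lifts to an abelian scheme over $\OO_K$ with $p$-divisible group $H\times H^\vee$. Its rational Tate module contains $V$.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $k_d-k_1\leq1$, apply Proposition \ref{abel}. Suppose that $k_d-k_1\geq2$. If $V_y$ comes from geometry, then $y$ is presentable by Proposition \ref{geomarith} and Theorem \ref{necessary}. Such $y$ form a meagre set by Theorem \ref{meagre}. Since $\Fl(K)^{\adm}$ is nonempty and open (Lemma \ref{open}), Baire's theorem shows that it contains other points.
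\end{proof}

\subsection{Finite residue fields}\label{finite}

In this paragraph $K$ is a finite extension of $\Qp$, and $D$ is a $\phi$-module of dimension $d$ over its maximal unramified subfield. The set $\Fl(K)$ is a $\Qp$-analytic manifold of dimension $[K:\Qp]\dim\Fl$.

\begin{proof}[Proof of Theorem D]
As in the proof of Proposition \ref{geomarith}, each representation $H^i_{\text{\'et}}(X_{\overline K},\Qp)(j)$ is a fibre $\LL_x[1/p]$, where $x\in S(K)$ and $(S,\LL)$ is built from a morphism of $\QQ$-varieties. There are countably many such pairs. Each $S(K)$ is covered by countably many polydiscs $U$, over each of which the conclusion of Theorem \ref{shimizu} holds after a finite extension $L/K$.

Fix $\LL$, $U$ and $L$, and let $\DD$ be the corresponding module over $L_0$. Let $b$ be its dimension, and assume that $b^2<c\,[K:\Qp]$. It is enough to show that the $y$ such that $V_y$ is a subquotient of $\LL_x[1/p]$ for some $x\in U(K)$ form a set of measure zero.

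Consider the pairs $(W,q)$, where $W$ is a $\phi$-stable $L_0$-subspace of $\DD$ and $q:W\to L_0\otimes D$ is a surjection of $\phi$-modules. They are the $\Qp$-points of a scheme $\mathcal P$ of finite type over $\Qp$. The $\Qp$-dimension of the space of morphisms between two $\phi$-modules is at most the product of their dimensions. If $w=\dim W$, then $d\leq w\leq b$, so the tangent space of $\mathcal P$ at $(W,q)$ has dimension at most
\[
\dim\on{Hom}_\phi(W,\DD/W)+\dim\on{Hom}_\phi(W,L_0\otimes D)\leq w(b-w)+wd\leq b^2 .
\]

Let $I$ be the set of $(x,W,q)\in U(K)\times\mathcal P(\Qp)$ such that the filtration $q(W_L\cap\fil^i_x\DD_L)$ of $D_L$ is a point of $\Fl(K)$. Every $y$ as above lies in the image of the resulting map $I\to\Fl(K)$. The set $I$ is locally defined by $\Qp$-analytic equations and inequations. It is therefore a countable union of $\Qp$-analytic manifolds, on each of which the dimensions of the spaces $W_L\cap\fil^i_x\DD_L$ are constant.

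On such a manifold the map to $\Fl(K)$ is analytic. By Griffiths transversality for $\DD$, it sends a tangent vector with zero component along $\mathcal P$ to a horizontal vector. So its rank is everywhere at most
\[
b^2+[K:\Qp](\dim\Fl-c)<[K:\Qp]\dim\Fl ,
\]
and its image has measure zero.
\end{proof}

\begin{rema}
The term $b^2$ accounts for the freedom in the choice of the subquotient. Over $\overline{\FF}_p$ this freedom is negligible, because $K$ has infinite dimension over $\Qp$. Over a finite residue field it dominates as soon as $b$ is large, which is why the argument gives no more than Theorem D.
\end{rema}

\appendix

\section{List of notations}

\noindent
Introduction: $k$, $K_0$, $\sigma$, $K$, $G_K$, $V_y$, $u$.

\noindent
\ref{secI}: $F$, $F_0$, $\Sigma_F$, $\nu$.

\noindent
\ref{locan}: $K^{\la}$.

\noindent
\ref{filt}: $D_0$, $D_F$, $k_a$, $\Fl$, $\Fl(K)^{\adm}$, $Y^i$, $c$.

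\noindent
\ref{locsys}: $\LL$, $\ddR(\LL)$, $\DD$.

\noindent
\ref{pres}: $\Omega$, $s$, $Y$, $z$.

\noindent
\ref{jets}: $\widehat\OO$, $\mm$, $\xi$, $J^i$, $M$.

\noindent
\ref{frob}: $\phi_n$, $D(n)$, $X$, $M_{j,l}$.

\end{document}
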